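\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm}
\usepackage{hyperref}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bF{\mathbb{F}}
\def\bL{\mathbb{L}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\fS{\mathfrak{S}}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Irrationality of motivic height zeta functions of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\bP^{N-1}$ be a smooth complex hypersurface of degree $d\ge3$. Its motivic height zeta function is the generating series of the classes of the spaces of degree $e$ maps $\bP^1\to X$. We show that this series is never rational when $N>2d$. In fact, the virtual Poincar\'e polynomials of these spaces satisfy no linear recurrence with coefficients polynomial in $e$. We first identify their limit with an Euler product, using a dimension count for maps with a base-point of high order. We then show that this product has more branch points than a recurrence would allow.
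\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivic height zeta functions}

Let $X\subset\bP^{N-1}$ be a smooth projective variety over $\bC$. For $e\ge0$, let $\Mor_e(X)$ be the space of morphisms $\bP^1\to X$ of degree $e$. Let $\bL$ be the class of $\bA^1$ in the Grothendieck ring of varieties, and write $\cM=K_0(\Var_\bC)[\bL^{-1}]$.

\begin{defn}
The \textbf{motivic height zeta function} of $X$ is
\begin{equation*}
Z_X(T)=\sum_{e\ge0}[\Mor_e(X)]\,T^e\in\cM[[T]].
\end{equation*}
It is \textbf{rational} if $R\cdot Z_X\in\cM[T]$ for some $R\in\cM[T]$ with $R(0)=1$.
\end{defn}

This is the geometric counterpart of the series counting $\bF_q(t)$-points by height, see \cite{wan,bourqui,cll}. In both settings, a basic question is whether the series is rational, so that the spaces of curves of bounded degree determine those of all degrees through a recurrence. We address the motivic question for hypersurfaces.

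We will use the virtual Poincar\'e polynomial
\begin{equation*}
P_Y(z)=\sum_{i,k}(-1)^i\dim\gr^W_kH^i_c(Y,\bQ)\,z^k,
\end{equation*}
which defines a ring homomorphism $\cM\to\bZ[z^{\pm1}]$ sending $\bL$ to $z^2$.

\begin{defn}
A series in $\bC(z)[[T]]$ is \textbf{$D$-finite} if it satisfies a non-zero linear differential equation in $T$ with coefficients in $\bC[z,T]$.
\end{defn}

It is equivalent to require that the coefficients of $T^e$ satisfy a non-zero linear recurrence with coefficients in $\bC[z,e]$. Rational and algebraic series are $D$-finite, and so are sums and products of $D$-finite series \cite{stanley}.

\subsection{Earlier results}

Removing common factors from tuples of binary forms gives
\begin{equation*}
Z_{\bP^{N-1}}(T)=[\bP^{N-1}]\cdot\frac{1-\bL T}{1-\bL^NT}.
\end{equation*}
For flag varieties, rationality statements come from the theory of Eisenstein series, see \cite{peyre} over finite fields and \cite{kapranov} in the motivic setting. Chambert-Loir and Loeser \cite{cll} prove rationality of the analogous series for integral points on equivariant compactifications of vector groups. For toric varieties, Bourqui \cite{bourqui} describes the height zeta function using motivic Euler products.

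From now on, $X=\{F=0\}\subset\bP^{N-1}$ is a smooth hypersurface of degree $d\ge3$, with $N\ge5$. Here, the known results concern the behavior of $\Mor_e(X)$ for large $e$. Its expected dimension is $\nu(e)-1$, where
\begin{equation*}
\nu(e)=N(e+1)-(de+1).
\end{equation*}
Write $w=z^{-1}$, let $\mu$ be the M\"obius function, and set
\begin{equation*}
c(w)=(1-w^2)\,w^{2N-4}P_X(w^{-1}),\qquad \pi_n(w)=\frac1n\sum_{j|n}\mu(n/j)\,(w^{-2j}+1).
\end{equation*}
By the Lefschetz theorem and the usual formula for the primitive Betti number of $X$,
\begin{equation}\label{c_formula}
c(w)=1+\beta w^{N-2}(1-w^2)-w^{2N-2},\qquad \beta=\frac{(1-d)^N+d-1}{d}.
\end{equation}
We may therefore form the Euler product
\begin{equation}\label{tau_def}
\tau(w)=\prod_{n\ge1}c(w^n)^{\pi_n(w)}:=\exp\left(\sum_{n\ge1}\pi_n(w)\log c(w^n)\right)\in\bQ[[w]].
\end{equation}

The circle method was applied to $\Mor_e(X)$ by Browning-Vishe \cite{bv}, and given a geometric form by Browning-Sawin \cite{bs}. Bilu-Browning \cite{bb} developed a motivic version, see also \cite{burel}. When $N>2^d(d-1)$, their asymptotic formula yields the $w$-adic limit
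\begin{equation}\label{limit_formula}
\lim_{e\to\infty}w^{2\nu(e)-2}P_{\Mor_e(X)}(w^{-1})=\frac{\tau(w)}{1-w^2}.
\end{equation}
For point counts over large finite fields, Hase-Liu \cite{hl_birch} has lowered the required number of variables from exponential to quadratic in $d$. To our knowledge, the rationality of $Z_X$ has not been decided for any smooth Fano hypersurface of degree at least $3$.

\subsection{Main results}

We answer the question negatively in a range linear in $d$, with no genericity assumption on $X$.

\begin{thm}\label{main_thm}
Let $X\subset\bP^{N-1}$ be a smooth complex hypersurface of degree $d$. Suppose that $d\ge3$ and $N>2d$. Then, the series
\begin{equation*}
\sum_{e\ge0}P_{\Mor_e(X)}(z)\,T^e
\end{equation*}
is not $D$-finite. In particular, it is transcendental over $\bC(z,T)$, and $Z_X(T)$ is not rational.
\end{thm}

This irrationality is of a different kind from that of Kapranov's zeta function, due to Larsen-Lunts \cite{ll}. The latter series always becomes rational upon passing to Poincar\'e polynomials.

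The proof has three steps. First, we establish \eqref{limit_formula} for all $N>2d$ (Proposition \ref{limit_prop}). The equation $F(f)=0$ is detected by linear functionals $\alpha$ on binary forms of degree $de$. As in \cite{hl_genus}, the major arcs are the functionals factoring through a divisor of small degree, and they produce the Euler product. Following Pugin \cite{pugin}, Sawin \cite{sawin} and Hase-Liu \cite{hl_birch}, we bound the other terms using Katz's estimate, which depends on the critical locus of the form $f\mapsto\alpha(F(f))$.

To control this locus, we observe that, if it is large, then it contains a tuple $f$ with a base-point of high order at \emph{any} prescribed point of $\bP^1$. Dividing out the base-point gives a singular form attached to maps of lower degree. When the point is general, a Wronskian argument shows that this happens for few $\alpha$ (Proposition \ref{dim_bound}).

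Second, we express $\tau(w)$ as a residue of the generating series. If the series is $D$-finite, it follows that $\tau$ continues analytically away from finitely many points (Proposition \ref{continuation}). Third, we show that $\tau$ has infinitely many branch points (Proposition \ref{branch}). The last step is modeled on Estermann's treatment of Euler products \cite{estermann}. The idea of ruling out $D$-finiteness through singularities in an auxiliary parameter is familiar from the work of Guttmann-Enting \cite{ge}.

\subsection{Further directions}

We comment on the limits of the result.

\begin{enumerate}
\item The hypothesis $d\ge3$ is used in Lemma \ref{root}. For a quadric, $c(w)$ equals $1-w^{2N-2}$ or $(1+w^{N-2})(1-w^N)$, and $\tau$ is a rational function.
\item We expect Theorem \ref{main_thm} to hold in most of the remaining Fano range $d<N\le2d$, but do not prove this. The argument for Proposition \ref{branch} applies whenever $N\ge5$. What is missing is Proposition \ref{limit_prop}.
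\item For $X$ defined over $\bZ$, we deduce that the numbers $\#\Mor_e(X)(\bF_q)$ satisfy no recurrence with coefficients polynomial in $e$ and $q$, see \S\ref{point_counts}. We do \emph{not} prove irrationality of the height zeta function over any single finite field.
\end{enumerate}

\section{Proof of Theorem \ref{main_thm}}

\subsection{Preliminaries}\label{prelim}

We assume throughout that $d\ge3$ and $N>2d$, and write
\begin{equation*}
\delta=\frac{N-2d}{d-1}>0.
\end{equation*}
Let $V_e=H^0(\bP^1,\cO(e))$, and let
\begin{equation*}
M_e=\{f\in V_e^N: F(f)=0\in V_{de}\}.
\end{equation*}
Up to scaling, a non-zero $f\in M_e$ is uniquely the product of a form of some degree $k\le e$ and a tuple defining a point of $\Mor_{e-k}(X)$. Hence,
\begin{equation}\label{cone_series}
\sum_{e\ge0}([M_e]-1)\,T^e=\frac{\bL-1}{(1-T)(1-\bL T)}\cdot Z_X(T).
\end{equation}
We will work with the normalized series
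\begin{equation*}
U(w,T)=\sum_{e\ge0}u_e(w)\,T^e,\qquad u_e(w)=w^{2\nu(e)}P_{M_e}(w^{-1}).
\end{equation*}
Since $\nu(e)=(N-d)e+N-1$, the normalization only rescales $T$ and the series by powers of $w$. By \eqref{cone_series}, it thus suffices to show that $U$ is not $D$-finite. We write $\ord$ for the order of vanishing at $w=0$.

We compute virtual Poincar\'e polynomials by counting points. For a prime power $q$, let $\cR_q$ be the ring of functions of $Q=q^n$, $n\ge1$, of the form
\begin{equation*}
a[Q]=\sum_\gamma m_\gamma\gamma^n.
\end{equation*}
Here, the sum is finite, $m_\gamma\in\bQ$, and the $\gamma$ are distinct complex numbers with $|\gamma|=q^{k(\gamma)/2}$ for some $k(\gamma)\in\bZ$. The $m_\gamma$ are determined by $a$. Passing to the \emph{weight polynomial}
\begin{equation*}
a(w)=\sum_\gamma m_\gamma w^{-k(\gamma)}
\end{equation*}
is a ring homomorphism with the following properties.

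\begin{enumerate}
\item[(W1)] The function $Q\mapsto a[Q^m]$ has weight polynomial $a(w^m)$.
\item[(W2)] If $a[Q]=O(Q^{-r/2})$ as $n\to\infty$, then $\ord a(w)\ge r$.
\item[(W3)] Finitely many complex varieties $Y$ admit models over a finitely generated subring $\Lambda\subset\bC$ such that, at every finite residue field $\bF_q$ of $\Lambda$, the function $\#Y(\bF_Q)$ lies in $\cR_q$ and has weight polynomial $P_Y(w^{-1})$. The ring $\Lambda$ may be enlarged at will.
\end{enumerate}

Property (W1) is clear. For (W2), note that $\sum_n a[q^n]t^n$ converges for $|t|<q^{r/2}$, and has a pole at $\gamma^{-1}$ whenever $m_\gamma\neq0$. For (W3), write $[Y]$ as an integer combination of classes of smooth projective varieties, spread out this relation, and apply smooth proper base change and \cite{deligne}.

Finally, we need the following case of Katz's estimate. It holds trivially when $G=0$.

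\begin{thm}[{\cite[Theorem 4]{katz}}]\label{katz_thm}
Let $G$ be a form of degree $d$ in $n$ variables over $\bF_Q$, where $d$ is prime to $Q$, and let $\psi$ be a non-trivial additive character. Suppose that the common zero locus of the partial derivatives of $G$ has codimension $s$ in $\bA^n$. Then,
\begin{equation*}
\Bigl|\sum_{x\in\bF_Q^n}\psi(G(x))\Bigr|\le C(n,d)\,Q^{n-s/2},
\end{equation*}
where $C(n,d)$ depends only on $n$ and $d$.
\end{thm}

\subsection{Imposing a base-point of high order}\label{basepoint_section}

Fix $e\ge1$. In this subsection, we work over an algebraically closed field of characteristic $0$ or greater than $de$. We assume that the partial derivatives $\partial_iF$ have no common zero other than the origin.

\begin{lem}\label{wronskian}
Let $0\le a\le n\le de$, and let $W\subset V_n$ be a subspace of dimension at most $a$. Then, for a general $\ell\in V_1$, we have $W\cap\ell^aV_{n-a}=0$.
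\end{lem}

\begin{proof}
We may assume that $b=\dim W$ is positive. Identify $V_n$ with the space of polynomials in $t$ of degree at most $n$, and choose a basis of $W$ with lowest terms $t^{n_1},\ldots,t^{n_b}$, where $n_1<\cdots<n_b$. The lowest coefficient of the Wronskian of this basis is $\prod_{i<j}(n_j-n_i)\neq0$. At a point where the Wronskian is non-zero, no non-zero element of $W$ vanishes to order $b$ or more.
\end{proof}

For $\alpha\in V_{de}^\vee$, the critical locus of the form $\alpha\circ F$ on $V_e^N$ is the cone
\begin{equation*}
\Sigma_\alpha=\{f\in V_e^N:\alpha(h\cdot\partial_iF(f))=0\text{ for all }h\in V_e\text{ and all }i\}.
\end{equation*}

\begin{defn}
For $0\le k\le e+1$, let $\cA_k\subset V_{de}^\vee$ be the locus of $\alpha$ for which $\codim\Sigma_\alpha<N(k+1)$.
\end{defn}

The loci $\cA_k$ are closed, by semicontinuity, and $\cA_{e+1}=V_{de}^\vee$. Suppose that $k\le e$, that $\alpha\in\cA_k$, and that $\ell\in V_1$ is non-zero. The subspace $\ell^{e-k}V_k^N$ has dimension $N(k+1)$, so it meets the cone $\Sigma_\alpha$ away from the origin. That is,
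\begin{equation}\label{basepoint}
\ell^{e-k}f'\in\Sigma_\alpha\quad\text{for some non-zero }f'\in V_k^N.
\end{equation}

\begin{prop}\label{dim_bound}
We have $\dim\cA_k\le dk$.
\end{prop}

\begin{proof}
This is clear for $k=e+1$, so let $k\le e$. Let $\Delta\subset V_{dk}^\vee$ be the closed set of $\alpha'$ for which the form $\alpha'\circ F$ on $V_k^N$ has a non-zero critical point. Then, $\Delta\neq V_{dk}^\vee$. Indeed, if $\alpha'$ is the sum of evaluations at $k+1$ distinct points, then $\alpha'\circ F$ is a sum of $k+1$ copies of $F$ in disjoint sets of variables.

For non-zero $\ell\in V_1$, define a linear map
\begin{equation*}
p_\ell:V_{de}^\vee\to V_{dk}^\vee,\qquad p_\ell(\alpha)(v)=\alpha(\ell^{d(e-k)}v).
\end{equation*}
Let $\alpha\in\cA_k$, and let $f'$ be as in \eqref{basepoint}. Taking $h=\ell^{e-k}h'$ in the definition of $\Sigma_\alpha$, we find that $p_\ell(\alpha)(h'\cdot\partial_iF(f'))=0$ for all $h'\in V_k$ and all $i$. Thus, $p_\ell(\cA_k)\subset\Delta$ for every $\ell$.

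Suppose that $\cA_k$ has a component $\cA$ of dimension at least $dk+1$. Let $\Theta\subset V_{de}^\vee$ be the tangent space of $\cA$ at a smooth point. Its annihilator $\Theta^\perp\subset V_{de}$ has dimension at most $d(e-k)$. By Lemma \ref{wronskian}, we have $\Theta^\perp\cap\ell^{d(e-k)}V_{dk}=0$ for general $\ell$. This says that $p_\ell(\Theta)=V_{dk}^\vee$. Hence, $p_\ell|_{\cA}$ is dominant, a contradiction.
\end{proof}

We say that $\alpha$ \emph{factors through} an effective divisor $D$ on $\bP^1$ if it kills all elements of $V_{de}$ vanishing on $D$. We call $\alpha$ \emph{major} if it factors through a divisor of degree at most $e$, and \emph{minor} otherwise.

\begin{prop}\label{minor_prop}
If $(d-1)k\le e$, then every $\alpha\in\cA_k$ is major.
\end{prop}

\begin{proof}
Suppose that $\alpha\in\cA_k$ is minor, and consider the pairing $(h,v)\mapsto\alpha(hv)$ on $V_e\times V_{(d-1)e}$. Its left kernel is zero, because $\alpha$ would factor through the divisor of any non-zero $h$ in it. Its right kernel $W$ therefore has dimension $(d-2)e\le(d-1)(e-k)$.

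Choose $\ell$ general, and let $f=\ell^{e-k}f'$ be as in \eqref{basepoint}. Each $\partial_iF(f)$ lies in $W$ and is divisible by $\ell^{(d-1)(e-k)}$, so is zero by Lemma \ref{wronskian}. Because $F$ is non-singular, this forces $f=0$, a contradiction.
\end{proof}

\subsection{The limit}\label{limit_section}

Define
\begin{equation}\label{S_def}
\fS(w)=\frac{\tau(w)}{(1-w^{2(N-d)})(1-w^{2(N-d-1)})}\in\bQ[[w]].
\end{equation}

\begin{prop}\label{limit_prop}
For all $e\ge1$, we have $\ord(u_e-\fS)\ge\delta e$. Moreover, \eqref{limit_formula} holds.
\end{prop}

\begin{proof}
Fix $e$, and apply (W3) to $X$ and $M_e$. After enlarging $\Lambda$, we obtain a residue field $\bF_q$ of characteristic greater than $de$ over which $F$ is non-singular. We work over $\bF_Q$, where $Q$ runs through the powers of $q$. Implied constants may depend on everything except $Q$. Orthogonality of characters gives
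\begin{equation}\label{fourier}
Q^{-\nu(e)}\#M_e(\bF_Q)=\sum_{\alpha\in V_{de}^\vee(\bF_Q)}S(\alpha),\qquad
S(\alpha)=Q^{-N(e+1)}\sum_{f\in V_e^N(\bF_Q)}\psi(\alpha(F(f))).
\end{equation}
We evaluate the right-hand side in four steps.

\smallskip
(1) \emph{Minor functionals.} Let $\alpha$ be minor, and let $k$ be the least index with $\alpha\in\cA_k$. By Proposition \ref{minor_prop}, we have $k>e/(d-1)$. As $\alpha\notin\cA_{k-1}$, we have $\codim\Sigma_\alpha\ge Nk$, so $S(\alpha)=O(Q^{-Nk/2})$ by Theorem \ref{katz_thm}. By Proposition \ref{dim_bound}, there are $O(Q^{dk})$ such $\alpha$. Therefore,
\begin{equation}\label{minor_sum}
\sum_{\alpha\text{ minor}}S(\alpha)=O(Q^{-\delta e/2}).
\end{equation}

\smallskip
(2) \emph{Local densities.} Set $\sigma_0=1$ and, for $m\ge1$,
\begin{equation*}
\sigma_m[Q]=Q^{-m(N-1)}\cdot\#\{x\in(\bF_Q[t]/t^m)^N:F(x)=0\},\qquad A_m=\sigma_m-\sigma_{m-1}.
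\end{equation*}
By Hensel's lemma, the solutions which are non-zero modulo $t$ contribute $Q^{1-N}(Q-1)\#X(\bF_Q)$ to $\sigma_m$. This function has weight polynomial $c(w)$. Writing the other solutions as $x=tx'$, we see that they contribute $Q^{m-N}$ if $m\le d$, and $Q^{d-N}\sigma_{m-d}[Q]$ if $m\ge d$. Thus, $\sigma_m\in\cR_q$, and
\begin{align*}
A_1(w)&=\beta w^{N-2}(1-w^2),\\
A_m(w)&=w^{2(N-m)}(1-w^2)&&(2\le m\le d),\\
A_m(w)&=w^{2(N-d)}A_{m-d}(w)&&(m>d).
\end{align*}
Write $\kappa=2(N-d)/d$. We conclude that
\begin{equation}\label{local_sum}
\ord A_m(w)\ge\kappa m,\qquad 1+\sum_{m\ge1}A_m(w)=\frac{c(w)}{1-w^{2(N-d)}}.
\end{equation}

\smallskip
(3) \emph{Major functionals.} Suppose that $\alpha$ factors through divisors $D_1,D_2$ of degree at most $e$. Because $H^1(\cO(de)(-\max(D_1,D_2)))=0$, it also factors through $\min(D_1,D_2)$. A major $\alpha$ thus factors through a unique minimal divisor $D_\alpha$ of degree at most $e$. By uniqueness, $D_\alpha$ is defined over $\bF_Q$.

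Let $D=\sum m_vv$ be an effective divisor over $\bF_Q$ of degree at most $e$. Both $V_e$ and $V_{de}$ surject onto the corresponding spaces of sections over $D$. The sum of $S(\alpha)$ over all $\alpha$ factoring through $D$ is $Q^{\deg D}$ times the proportion of $f$ with $F(f)|_D=0$, and so equals $\prod_v\sigma_{m_v}[Q^{\deg v}]$. By M\"obius inversion,
\begin{equation*}
\sum_{\alpha:\,D_\alpha=D}S(\alpha)=\prod_{v:\,m_v>0}A_{m_v}[Q^{\deg v}].
\end{equation*}
Let $\pi_n[Q]$ be the number of closed points of degree $n$ on $\bP^1_{\bF_Q}$; its weight polynomial is $\pi_n(w)$. Summing over $D$, we find that the major functionals contribute $\sum_{m\le e}B_m[Q]$, where
\begin{equation}\label{B_def}
\sum_{m\ge0}B_m[Q]\,y^m=\exp\left(\sum_{n\ge1}\pi_n[Q]\log\Bigl(1+\sum_{j\ge1}A_j[Q^n]\,y^{jn}\Bigr)\right).
\end{equation}

\smallskip
(4) \emph{Passing to weights.} By \eqref{B_def}, we have $B_m\in\cR_q$. From \eqref{fourier}, \eqref{minor_sum} and (W2), we obtain
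\begin{equation}\label{truncated}
\ord\Bigl(u_e(w)-\sum_{m\le e}B_m(w)\Bigr)\ge\delta e.
\end{equation}
By (W1), the $B_m(w)$ are given by \eqref{B_def} with $\pi_n(w)$ and $A_j(w^n)$ in place of $\pi_n[Q]$ and $A_j[Q^n]$. Since $\ord\pi_n=-2n$, the bound in \eqref{local_sum} gives
\begin{equation*}
\ord B_m(w)\ge(\kappa-2)m=\frac{2(N-2d)}{d}\cdot m\ge\delta m,
\end{equation*}
and the same bound holds for the coefficient of $y^m$ inside the exponential. We may therefore set $y=1$, and \eqref{local_sum} yields
\begin{equation*}
\sum_{m\ge0}B_m(w)=\tau(w)\prod_{n\ge1}(1-\xi^n)^{-\pi_n(w)},\qquad \xi=w^{2(N-d)}.
\end{equation*}
Because $\sum_{n|m}n\pi_n(w)=w^{-2m}+1$, the last product equals $(1-\xi)^{-1}(1-w^{-2}\xi)^{-1}$. Hence, $\sum_mB_m(w)=\fS(w)$, and the first claim follows from \eqref{truncated}.

Finally, for $e\ge2$, equation \eqref{cone_series} gives
\begin{equation*}
(1-w^2)\,w^{2\nu(e)-2}P_{\Mor_e(X)}(w^{-1})=u_e-(1+w^{-2})\,\xi u_{e-1}+w^{-2}\xi^2u_{e-2}.
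\end{equation*}
The right-hand side converges to $(1-\xi)(1-w^{-2}\xi)\,\fS=\tau$, which proves \eqref{limit_formula}.
\end{proof}

\subsection{Analytic continuation}\label{continuation_section}

We now pass from formal series to holomorphic functions.

\begin{lem}\label{convergence}
The series $U$ is holomorphic on a neighborhood of $\bC\times\{0\}$. Moreover, for some $\epsilon>0$, the series $(1-T)U$ is holomorphic on $\{|w|<\epsilon,\ |T|<2\}$, and its restriction to $T=1$ has Taylor series $\fS$.
\end{lem}

\begin{proof}
By Proposition \ref{limit_prop}, or directly when $e=0$, each $u_e$ is a polynomial in $w$. Its degree is at most $2\nu(e)\le2N(e+1)$.

The sum of the absolute values of the coefficients of $u_e$ is at most $\sum_i\dim H^i_c(M_e)$. As $M_e$ is a cone, $H^i_c(M_e)$ is the reduced cohomology in degree $i-1$ of its intersection with the unit sphere. This intersection is cut out in $\bR^{2N(e+1)}$ by equations of degree at most $d$. By \cite[Theorem 2]{milnor}, a subset of $\bR^m$ defined by any number of such equations has total Betti number at most $d(2d-1)^{m-1}$. The coefficients of $u_e$ thus have absolute sum at most $C^{e+1}$, where $C=(2d)^{2N}$.

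It follows that $|u_e(w)|\le C^{e+1}\max(1,|w|)^{2N(e+1)}$, which gives the first claim. For $e\ge2$ and $|w|\le1$, Proposition \ref{limit_prop} also gives
\begin{equation*}
|u_e(w)-u_{e-1}(w)|\le2C^{e+1}|w|^{\delta(e-1)}.
\end{equation*}
Choose $\epsilon$ with $2C\epsilon^\delta<1$. Then, $(1-T)U$ converges uniformly on the stated domain. Its value at $T=1$ is the uniform limit of the $u_e$, whose Taylor series is $\fS$.
\end{proof}

\begin{prop}\label{continuation}
Suppose that $U$ is $D$-finite. Then, there is a finite set $E\subset\bC$ such that $\fS$ continues holomorphically along every path in $\bC\setminus E$ starting in $\{|w|<\epsilon\}$.
\end{prop}

\begin{proof}
Suppose that
\begin{equation}\label{ode}
\sum_{j=0}^ra_j(w,T)\,\partial_T^jU=0,
\end{equation}
where $a_j\in\bC[w,T]$ and $a_r\neq0$. Let $\Gamma\subset\bC^2$ be the zero set of $T(T-1)a_r$, and let $\Gamma_w$ be its fiber over $w$. Choose a finite set $E$ outside of which the projection of $\Gamma$ to the $w$-line is a finite unramified covering.

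Let $\gamma:[0,1]\to\bC\setminus E$ be a path with $|\gamma(0)|<\epsilon$. The points of $\Gamma_{\gamma(s)}$ move continuously with $s$ and never collide. By compactness and Lemma \ref{convergence}, there exists $T_0\in(0,1)$ such that, for all $w$ near the image of $\gamma$, the disc $|T|\le T_0$ lies in the domain of convergence of $U$ and meets $\Gamma_w$ only at $0$.

Choose a loop $\lambda_0$ based at $T_0$, contained in $\{|T|<2\}\setminus\Gamma_{\gamma(0)}$, and winding once around $1$. For $w$ near $\gamma(0)$, Lemma \ref{convergence} gives
\begin{equation*}
\fS(w)=-\frac{1}{2\pi i}\int_{\lambda_0}U(w,T)\,dT.
\end{equation*}
Extend the motion of the points of $\Gamma_{\gamma(s)}$ to an isotopy of $\bC$ fixing $T_0$. This deforms $\lambda_0$ through loops $\lambda_s$ in $\bC\setminus\Gamma_{\gamma(s)}$, all based at $T_0$.

For $w$ near $\gamma(s)$, the equation \eqref{ode} has no singular point on $\lambda_s$. The germ of $U(w,\cdot)$ at $T_0$ therefore continues along $\lambda_s$. Let $I_s(w)$ be the integral of this continuation over $\lambda_s$. The equation and the initial values at $T_0$ depend holomorphically on $w$, so $I_s$ is holomorphic near $\gamma(s)$.

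If $s'$ is close to $s$ and $w$ is close to $\gamma(s)$, then $\lambda_s$ and $\lambda_{s'}$ are homotopic as based loops in $\bC\setminus\Gamma_w$. Hence, $I_s(w)=I_{s'}(w)$. The functions $-I_s/2\pi i$ thus continue $\fS$ along $\gamma$.
\end{proof}

\subsection{Branch points of the Euler product}\label{branch_section}

Let $\bD$ be the open unit disc, and let
\begin{equation*}
\Xi=\{w\in\bD: c(w^n)=0\text{ for some }n\ge1\}.
\end{equation*}
Because $c(0)=1$, the set $\Xi$ does not contain $0$, and it meets each compact subset of $\bD$ in finitely many points.

\begin{lem}\label{root}
The set $\Xi$ is infinite.
\end{lem}

\begin{proof}
It suffices to find one zero of $c$ in $\bD$, because all of its $n$-th roots then lie in $\Xi$. By \eqref{c_formula}, the product of the $2N-2$ zeros $\rho$ of $c$ has absolute value $1$. If none lies in $\bD$, then all lie on the unit circle. Comparing coefficients of $w^{N-2}$ in $\log c(w)=\sum_\rho\log(1-w/\rho)$, we would obtain
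\begin{equation*}
(N-2)\,|\beta|=\Bigl|\sum_\rho\rho^{-(N-2)}\Bigr|\le2N-2,
\end{equation*}
so $|\beta|<3$. However, for $d\ge3$ and $N\ge5$, we have
\begin{equation*}
|\beta|\ge\frac{d-1}{d}\left((d-1)^{N-1}-1\right)\ge10.\qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{branch}
Let $\gamma$ be a path in $\bD\setminus\{0\}$ which starts sufficiently close to $0$, ends at a point $w_0\in\Xi$, and otherwise avoids $\Xi$. Then, $\tau$ does not continue holomorphically along $\gamma$ to $w_0$.
\end{prop}

\begin{proof}
Choose $r<1$ such that $\gamma$ lies in $\{|w|<r\}$. On this disc, we have $|\pi_n(w)|\le2|w|^{-2n}$. For $n$ large, the principal branch of $\log c(w^n)$ is defined on the whole disc and is $O(|w|^{(N-2)n})$, uniformly in $n$. As $N>4$, there is an $n_0$ such that the terms with $n>n_0$ in
\begin{equation*}
\log\tau(w)=\sum_{n\ge1}\pi_n(w)\log c(w^n)
\end{equation*}
sum to a holomorphic function on $\{|w|<r\}$.

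The remaining terms continue along $\gamma$ up to, but excluding, $w_0$. Near $w_0$, the resulting branch has the form
\begin{equation*}
\log\tau(w)=\varphi(w)\log(w-w_0)+H(w),\qquad \varphi(w)=\sum_{n\le n_0}m_n\pi_n(w).
\end{equation*}
Here, $H$ is holomorphic at $w_0$, and $m_n$ is the order of vanishing of $c(w^n)$ at $w_0$. If $n$ is the largest index with $m_n>0$, then the Laurent polynomial $\varphi$ has a pole of order $2n$ at $0$. In particular, $\varphi'$ is not identically zero.

Differentiating gives
\begin{equation*}
\log(w-w_0)=\frac{1}{\varphi'(w)}\left(\frac{\tau'(w)}{\tau(w)}-\frac{\varphi(w)}{w-w_0}-H'(w)\right).
\end{equation*}
If $\tau$ continued holomorphically to $w_0$, then the right-hand side would be a single-valued meromorphic function near $w_0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
By \S\ref{prelim}, it is enough to show that $U$ is not $D$-finite. Suppose that it is, and let $E$ be as in Proposition \ref{continuation}. By Lemma \ref{root}, we may choose $w_0\in\Xi\setminus E$. Join a point close to $0$ to $w_0$ by a path in $\bD\setminus(E\cup\{0\})$ which meets $\Xi$ only at its endpoint. Then, $\fS$ continues holomorphically along the whole path. By \eqref{S_def}, so does $\tau$, contradicting Proposition \ref{branch}.
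\end{proof}

\subsection{Point counts}\label{point_counts}

We end with a consequence over finite fields.

\begin{cor}
In the situation of Theorem \ref{main_thm}, suppose that $F$ has integer coefficients. Then, there do not exist $a_0,\ldots,a_r\in\bQ[e,q]$, not all zero, such that
\begin{equation*}
\sum_{j=0}^ra_j(e,q)\cdot\#\Mor_{e+j}(X)(\bF_q)=0
\end{equation*}
for all $e\ge0$ and all $\bF_q$ whose characteristic is sufficiently large in terms of $e$.
\end{cor}

\begin{proof}
Suppose otherwise. Fix $e$, and apply (W3) to $\Mor_e(X),\ldots,\Mor_{e+r}(X)$, inverting the finitely many excluded primes. Over the extensions of a residue field, the recurrence is an identity in $\cR_q$. Taking weight polynomials gives
\begin{equation*}
\sum_{j=0}^ra_j(e,z^2)\,P_{\Mor_{e+j}(X)}(z)=0.
\end{equation*}
This holds for every $e$, contradicting Theorem \ref{main_thm}.
\end{proof}

\end{document}
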